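\documentclass[11pt, twoside, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb R}
\renewcommand\S{\mathbb S}
\renewcommand\H{\mathcal H}
\newcommand\B{\mathcal B}
\newcommand\W{\mathcal W}
\newcommand\M{\mathcal M}
\newcommand{\capacity}{\mathrm{cap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand\p{\partial}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Uniqueness in the singular Yamabe problem]{Uniqueness in the singular Yamabe problem for scalar negative metrics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\S^n$, $n\ge3$, be a domain carrying a complete conformal metric of scalar curvature $-1$. We prove that this metric is unique if and only if the Bessel capacity $\mathcal C_{2,\frac{n+2}4}$ of $\S^n\setminus\Omega$ cannot be lowered, in any ball, by deleting a set of zero $\mathcal C_{1+\frac2n,\frac n2}$ capacity. The same condition decides whether the Schwarz lemma for scalar curvature holds on $\Omega$. The condition can fail in every dimension. There is a Cantor set whose complement carries complete conformal metrics of scalar curvature $-1$, $0$ and $1$, infinitely many of the first kind. On this domain complete Yamabe flows are not determined by their initial metrics.
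\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $\Omega$ be a domain in the unit sphere $\S^n$, $n\ge3$, with nonempty complement $K$. The singular Yamabe problem asks for a complete metric of constant scalar curvature on $\Omega$ which is conformal to the round metric (below, simply \emph{conformal}). The negative case goes back to Loewner and Nirenberg \cite{LN}, who were looking for a higher dimensional version of the Poincar\'e metric. On a plane domain the Poincar\'e metric is singled out by the Schwarz lemma of Ahlfors and Yau: a complete conformal metric of curvature at least $-1$ dominates every conformal metric of curvature at most $-1$. In particular, there is at most one complete conformal metric of curvature $-1$. We determine the domains in $\S^n$ for which these two statements remain true.

Put
\[
m=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad q=\frac p{p-1}=\frac{n+2}4 .
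\]
After a stereographic projection from a point of $\Omega$ and a dilation, $K$ is a compact subset of the unit ball of $\R^n$. The metric
\begin{equation}\label{eq:gu}
g_u=\frac{4(n-1)}{n-2}\,u^{\frac4{n-2}}g_E
\quad\text{has scalar curvature}\quad R(g_u)=-u^{-p}\Delta u ,
\end{equation}
so the problem with $R=-1$ reads
\begin{equation}\label{PDE}
\Delta u=u^p,\quad u>0\quad\text{in }\R^n\setminus K,\qquad g_u\ \text{is complete in }\Omega .
\end{equation}

Existence is governed by two Bessel capacities, $\B=\mathcal C_{2,q}$ and $\capacity=\mathcal C_{1+\frac2n,\frac n2}$. Following work of Loewner and Nirenberg, Aviles \cite{Av}, V\'eron \cite{Ve} and Finn \cite{Fi}, Labutin \cite{La2} proved that \eqref{PDE} is solvable if and only if
\begin{equation}\label{eq:Lab}
\int_0^1\left(\frac{\B(K\cap B(\xi,r))}{r^m}\right)^{\frac1m}\frac{dr}r=\infty
\qquad\text{for every }\xi\in K .
\end{equation}
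Nonnegative scalar curvature forces $K$ to be small, by a theorem of Schoen and Yau \cite{SY}. Karakhanyan \cite{Ka} showed that a complete scalar flat conformal metric exists exactly when $\capacity(K)=0$. For the positive case see \cite{Sc,MP,LZ}, and for a survey see \cite{McO}.

Uniqueness has been known only under additional hypotheses. It was established for smooth boundaries in \cite{LN}, and by Mazzeo \cite{Mz} when $K$ is a smooth submanifold. The Schwarz lemmas of Yau \cite{Ya} and of Ratto, Rigoli and V\'eron \cite{RRV} require a lower bound on the sectional or Ricci curvature of the complete metric, and no such bound is available for a general $K$. The closest result for irregular domains is due to Marcus and V\'eron \cite{MV2}. It gives, under a weak condition on the exterior of the domain, uniqueness among the solutions that tend to infinity at the boundary, which is a different requirement from completeness. As far as we know, there has been neither a criterion for uniqueness in \eqref{PDE} nor an example where it fails.

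It turns out that uniqueness in the negative case is decided by the capacity of the scalar flat problem. For $E\subset\R^n$ define
\[
\B^*(E)=\inf\{\B(E\setminus N):\ \capacity(N)=0\}.
\]
A property holds \emph{$\B$-quasi everywhere} if it holds outside a set of zero $\B$ capacity. Our main result is the following.

\begin{theorem}\label{th-A}
Let $\Omega\subset\S^n$, $n\ge3$, be a domain which carries a complete conformal metric of scalar curvature $-1$, and let $K=\S^n\setminus\Omega$. The following are equivalent:
\begin{itemize}
\item[(i)] This metric is unique.
\item[(ii)] If $g,g'$ are conformal metrics on $\Omega$, $g$ is complete and $R(g)\ge-1\ge R(g')$, then $g'\le g$.
\item[(iii)] $\B^*(K\cap B)=\B(K\cap B)$ for every open ball $B\subset\R^n$.
\item[(iv)] For $\B$-quasi every $\xi\in K$,
\[
\int_0^1\left(\frac{\B^*(K\cap B(\xi,r))}{r^m}\right)^{\frac2m}\frac{dr}r=\infty .
\]
\end{itemize}
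If these properties fail, then $\Omega$ carries infinitely many complete conformal metrics of scalar curvature $-1$.
\end{theorem}

Nothing is assumed about the structure of $K$, or about the metrics beyond their scalar curvature. The main step is a lower bound which holds on every domain.

\begin{theorem}\label{th-B}
Let $K\subset B(0,1)$ be compact with connected complement. If $g_u$ is a complete metric on $\S^n\setminus K$ with $R(g_u)\ge-1$, then
\[
u(x)\ge c(n)\int_0^\infty \frac{\B^*(K\cap B(x,r))}{r^{n-2}}\,\frac{dr}r
\qquad\text{for all }x\in\R^n\setminus K .
\]
\end{theorem}

If $R(g_u)\ge0$, then Theorem \ref{th-B} applies to $\eps u$ for every $\eps>0$ and gives $\B^*(K)=0$. Since $\B$-null sets are $\capacity$-null \cite[Theorem 5.5.1]{AH}, this means that $\capacity(K)=0$. Thus the estimate contains the necessity part of Karakhanyan's theorem.

Both alternatives in Theorem \ref{th-A} occur. We write $\H^d_\infty$ for the Hausdorff content.

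\begin{cor}\label{cor:unique}
Suppose that for each $\xi\in\p\Omega$ there is $d>\frac{n-2}2$ with
\[
\limsup_{r\to0}\,r^{-d}\,\H^d_\infty(K\cap B(\xi,r))>0 .
\]
Then $\Omega$ carries exactly one complete conformal metric of scalar curvature $-1$. In particular, this is true for every domain in $\S^3$ whose complement has no one-point components.
\end{cor}

\begin{theorem}\label{th-C}
For every $n\ge3$ there is a Cantor set $K\subset\S^n$ whose complement carries complete conformal metrics of scalar curvature $-1$, $0$ and $1$ which are bi-Lipschitz equivalent to one another. It carries a continuum of complete conformal metrics of scalar curvature $-1$.
\end{theorem}

So, in contrast with the compact case, a conformal class does not determine the sign of the constant. There is also a consequence for the Yamabe flow $\p_tg=-R(g)g$. On surfaces, Topping \cite{To} proved that a flow which is complete for $t>0$ is determined by its initial metric. For complete flows in higher dimensions see \cite{Sz}, and for related nonuniqueness results on the fast diffusion equation see \cite{GIM}.

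\begin{cor}\label{cor:flow}
Let $\Omega$ be as in Theorem \ref{th-A}, and suppose that {\rm(iii)} fails. Then some complete conformal metric of scalar curvature $-1$ on $\Omega$ is the initial value of two different smooth Yamabe flows, both defined and complete for all $t\ge0$.
\end{cor}

To prove Theorem \ref{th-B} we use the operator $-\Delta+u^{p-1}$ to split $K$ into a singular and a regular part. This idea comes from the theory of the fine boundary trace of Dynkin and Kuznetsov \cite{DK} and Marcus \cite{Ma}. The new point is that completeness makes the regular part $\capacity$-null. For the converse we minimize an energy which mixes the Wolff potentials of the two capacities. We rely on the capacitary estimates of \cite{La1,MV2}, and we borrow from \cite{La2,Ka} the device of finding a short curve by integration in polar coordinates.

Section \ref{sec:2} collects the facts we need about capacities, solutions with measure data and lengths of curves. Theorem \ref{th-B} is proved in Section \ref{sec:3}. In Section \ref{sec:4} we deduce that (iii) implies (ii) and (i), and that (iii) is equivalent to (iv). Section \ref{sec:5} contains the implication (i)$\Rightarrow$(iii). Theorem \ref{th-C} and the corollaries are proved in Section \ref{sec:6}.

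\section{Background}\label{sec:2}

We write $B_r=B(0,r)$. Measures are finite and nonnegative, $\|\mu\|$ is the mass of $\mu$, and $I\mu=c_n|x|^{2-n}*\mu$ is its Newtonian potential, normalized by $-\Delta I\mu=\mu$. Note that $p-1=2/m$.

\subsection{Reduction to $\R^n$}
From now on $K\subset B_1$ and $\Omega=\R^n\setminus K$. The point at infinity is added to $\Omega$ whenever we speak of metrics. A \emph{conformal factor} is a smooth function $u>0$ on $\Omega$ such that $g_u$ extends to a smooth metric at infinity. Such a function is comparable to $|x|^{2-n}$ for large $|x|$. We call $u$ \emph{complete} if $g_u$ is complete. By \eqref{eq:gu}, $R(g_u)\ge-1$ means that $\Delta u\le u^p$.

The following facts are from \cite{LN}; see also \cite[Section 2.1]{La2}. Every positive solution of $\Delta u=u^p$ in $\Omega$ is a conformal factor. For each compact set $E$ the equation has a maximal nonnegative solution $U_E$ in $\R^n\setminus E$, and $U_E$ dominates all nonnegative subsolutions there. We put $U=U_K$. Thus \eqref{PDE} is solvable if and only if $U$ is positive and complete.

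\subsection{Capacities and Wolff potentials}
With $G_\alpha$ the Bessel kernel,
\[
\mathcal C_{\alpha,s}(E)=\inf\{\|f\|_{L^s}^s:\ f\ge0,\ G_\alpha*f\ge1\text{ on }E\}.
\]
For both $\B$ and $\capacity$ we have $n-\alpha s=m$. Set
\[
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^m},\qquad
\W_i^\mu(x)=\int_0^1\theta_\mu(x,r)^{\frac im}\frac{dr}r,\quad i=1,2 .
\]
Then $\W_1^\mu$ is the Wolff potential associated with $\capacity$, and $\W_2^\mu$ is the one associated with $\B$. We use the following results; see \cite{HW} and \cite[Chapters 2, 4, 5 and 6]{AH}.

\begin{itemize}
\item[(P1)] Both capacities are countably subadditive, outer regular and continuous along increasing sequences. They are inner regular on Borel sets.
\item[(P2)] A Borel set has positive $\capacity$ capacity if and only if it contains the support of a measure $\mu\ne0$ with $\int\W_1^\mu d\mu<\infty$. The same holds for $\B$ and $\W_2$. For $\mu$ supported in $B_1$ we have Wolff's inequality $\|I\mu\|_{L^p}^p\asymp\int\W_2^\mu d\mu$.
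\item[(P3)] $\capacity(\{\W_1^\mu=\infty\})=0$ for every measure $\mu$.
\item[(P4)] Call $E$ \emph{thick} at $\xi$ if $\int_0^1(r^{-m}\B(E\cap B(\xi,r)))^{2/m}\frac{dr}r=\infty$. Every set is thick at $\B$-quasi all of its points. The value $\B(E)$ does not change if we add to $E$ the points at which it is thick.
\item[(P5)] Let $m<d\le n$. If $\capacity(N)=0$, then $\H^d_\infty(N)=0$. For $E\subset B_1$ we have $\B(E)\ge c(n,d)\H^d_\infty(E)^{m/d}$.
\end{itemize}

\subsection{Solutions with measure data}
For $E\subset B_1$ let $\M(E)$ be the set of measures $\mu$ with compact support contained in $E$ and $I\mu\in L^p(\R^n)$. These measures belong to $W^{-2,p}(\R^n)$. For $\mu\in\M(E)$ there is a unique nonnegative $u_\mu\in L^p(\R^n)$ with
\begin{equation}\label{eq:umu}
-\Delta u_\mu+u_\mu^p=\mu\quad\text{in }\R^n,\qquad u_\mu+I(u_\mu^p)=I\mu ,
\end{equation}
and $u_\mu$ increases with $\mu$; see \cite{BP,MV2}. Off the support of $\mu$ it is a smooth solution of $\Delta u=u^p$. The next result is due to Labutin \cite{La1,La2} and Marcus and V\'eron \cite{MV2}.

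\begin{prop}\label{prop:MV}
Let $E\subset B_1$ be compact and put
\[
\mathcal U_E(x)=\int_0^\infty\frac{\B(E\cap B(x,r))}{r^{n-2}}\,\frac{dr}r .
\]
Then, for $x\notin E$,
\[
c(n)\,\mathcal U_E(x)\le\sup_{\mu\in\M(E)}u_\mu(x)\le U_E(x)\le C(n)\,\mathcal U_E(x).
\]
\end{prop}

In \cite{MV2} the potential is written as a sum over rescaled dyadic annuli. That sum is comparable to $\mathcal U_E$ by subadditivity and scaling. We also need a condition under which $u_\mu$ is comparable to $I\mu$.

\begin{lemma}\label{lem:linear}
Let $\mu$ be supported in $B_1$, and let $\W_2^\mu\le A$ hold $\mu$-almost everywhere. Then $\|I\mu\|_{L^p}^p\le C(n)A\|\mu\|$, and almost everywhere
\begin{equation}\label{eq:KV}
I\big((I\mu)^p\big)\le C(n,A)\,I\mu,\qquad u_\mu\ge c(n,A)\,I\mu .
\end{equation}
\end{lemma}

\begin{proof}
By (P2), $\|I(\mu|_E)\|_{L^p}^p\le CA\mu(E)$ for every Borel set $E$. If $f\ge0$ and $If\ge1$ on $E$, then
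\[
\mu(E)\le\int f\,I(\mu|_E)\,dx\le C\|f\|_{L^q}(A\mu(E))^{1/p}.
\]
Hence $\mu(E)\le C(n,A)\inf\{\|f\|_{L^q}^q: f\ge0,\ If\ge1\text{ on }E\}$. By a theorem of Maz'ya and Verbitsky \cite{MzV}, this capacitary inequality implies the first estimate in \eqref{eq:KV}, with a constant $C_0=C_0(n,A)$. Choose $s\le1$ with $C_0s^{p-1}\le\frac12$. By \eqref{eq:umu},
\[
u_\mu\ge u_{s\mu}\ge sI\mu-s^pI\big((I\mu)^p\big)\ge\tfrac s2I\mu. \qedhere
\]
\end{proof}

\subsection{Length of divergent curves}
A curve $\gamma:[0,T)\to\Omega$ is \emph{divergent} if $\dist(\gamma(t),K)\to0$ as $t\to T$. By the Hopf--Rinow theorem, a conformal factor $u$ is complete if and only if $\int_\gamma u^{1/m}ds=\infty$ for every locally rectifiable divergent curve. If $u$ has a positive lower bound near $K$, then a divergent curve with $\int_\gamma u^{1/m}ds<\infty$ has finite Euclidean length near its end, so it converges to a point of $K$.

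The following two estimates are from \cite{Ka}. We include a proof because we need them for arbitrary measures.

\begin{lemma}\label{lem:length}
Let $\mu$ be a measure and $\xi\in\R^n$.
\begin{itemize}
\item[(a)] If $\gamma$ starts on $\p B(\xi,\rho)$ and converges to $\xi$, then
\[
\int_\gamma(I\mu)^{\frac1m}ds\ge c(n)\int_0^\rho\theta_\mu(\xi,r)^{\frac1m}\frac{dr}r .
\]
\item[(b)] If $\W_1^\mu(\xi)<\infty$, then $\int_0^{1/4}I\mu(\xi+r\omega)^{1/m}dr<\infty$ for almost every unit vector $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $I\mu\ge c\,r^{-m}\theta_\mu(\xi,r)$ on $\p B(\xi,r)$.

For (b) let $\xi=0$, $r_k=2^{-k}$ and $\theta_k=\theta_\mu(0,r_k)$, so that $\sum\theta_k^{1/m}<\infty$. On the annulus $A_k=B_{r_{k+1}}\setminus B_{r_{k+2}}$, $k\ge1$, we have
\[
I\mu\le I(\mu|_{B_{r_k}})+C\sum_{0\le j<k}\theta_jr_j^{-m}+C\|\mu\| .
\]
Since $\frac1m<\frac n{n-2}$, the mean value of $I(\mu|_{B_{r_k}})^{1/m}$ over $A_k$ is at most $C(\theta_kr_k^{-m})^{1/m}$. This follows from Minkowski's inequality if $m\le1$ and from Jensen's inequality if $m>1$. Therefore
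\[
\int_{A_k}\frac{(I\mu)^{1/m}}{|x|^{n-1}}\,dx\le C\Big(\sum_{0\le j\le k}2^{-m(k-j)}\theta_j+2^{-mk}\|\mu\|\Big)^{\frac1m}.
\]
Convolution with a geometrically decaying sequence preserves $\ell^{1/m}$, so the right side is summable in $k$. Passing to polar coordinates gives (b).
\end{proof}

\section{Proof of Theorem \ref{th-B}: completeness implies a lower bound}\label{sec:3}

In this section $u$ is a complete conformal factor with $\Delta u\le u^p$. Put
\[
V=u^{p-1}=u^{2/m},\qquad L=-\Delta+V,
\]
so that $Lu\ge0$. Completeness gives a maximum principle for $L$ which needs no boundary condition on $K$.

\begin{lemma}\label{lem:max}
Let $y$ be locally Lipschitz in $\Omega$. If $Ly\le0$ in the weak sense and $y\le C(1+|x|)^{2-n}$, then $y\le0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and let $z=(y-\eps u)_+$. Then $Lz\le0$. On the set $\{z>0\}$ we have $u\le y/\eps$, so $Vz^2\le C_\eps(1+|x|)^{-2n}$. Hence
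\begin{equation}\label{eq:Vz}
\int_\Omega Vz^2\,dx<\infty .
\end{equation}
Testing $Lz\le0$ with $\chi^2z$ gives
\[
\int V\chi^2z^2\,dx\le\int z^2|\nabla\chi|^2dx
\]
for every Lipschitz $\chi$ with compact support in $\Omega$. As $z=O(|x|^{2-n})$, a cutoff at $|x|\sim T$ contributes $O(T^{2-n})$ to the right side. So the inequality also holds for Lipschitz $\chi$ which vanish near $K$ and equal $1$ near infinity.

Let $d$ be the $g_u$-distance from the point at infinity. Then $|\nabla d|^2\le CV$, and by completeness $d\to\infty$ at $K$. Take $\chi=\min\{1,(2-d/T)_+\}$. We obtain
\[
\int_{\{d<T\}}Vz^2dx\le\frac C{T^2}\int_\Omega Vz^2dx .
\]
By \eqref{eq:Vz}, letting $T\to\infty$ gives $z=0$. Thus $y\le\eps u$ for every $\eps>0$.
\end{proof}

Next we split $K$ into two parts. Choose decreasing compact sets $K_j\subset B_1$ with smooth boundary, which contain $K$ in their interiors and satisfy $\bigcap K_j=K$. Let $G^j(x,y)$ be the minimal Green function of $L$ in $\R^n\setminus K_j$. These functions increase to the minimal Green function $G(x,y)$ of $L$ in $\Omega$, and $G(x,y)\le c_n|x-y|^{2-n}$.

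Let $\zeta_j\in C(\overline{B_2})$ be the solution of
\[
L\zeta_j=0\ \text{ in }B_2\setminus K_j,\qquad \zeta_j=0\ \text{ on }K_j,\qquad\zeta_j=1\ \text{ on }\p B_2 .
\]
Then $0\le\zeta_j\le\zeta_{j+1}\le1$, and $\zeta_j$ is subharmonic in $B_2$. Let $\zeta$ be the upper semicontinuous regularization of $\lim\zeta_j$. By Cartan's convergence theorem \cite[Chapter 5]{AG}, $\zeta$ is subharmonic in $B_2$ and coincides with $\lim\zeta_j$ outside a polar set. Here and below, polar and thin refer to classical potential theory. In the connected open set $B_2\setminus K$ the convergence is locally uniform, $L\zeta=0$ and $\zeta>0$. Define
\[
N=\{\xi\in K:\ \zeta(\xi)>0\}.
\]
This is a Borel set. It is polar, because every $\zeta_j$ vanishes on $K$.

\begin{lemma}\label{lem:singular}
If $\mu\in\M(K\setminus N)$, then $u\ge u_\mu$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $w=(u_\mu-u)_+$. Since $a^p-b^p\ge b^{p-1}(a-b)$ for $a\ge b\ge 0$, Kato's inequality gives $Lw\le0$ in $\Omega$. Also $w\le I\mu$.

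Let $\varphi_r\ge0$ be a smooth radial mollifier supported in $B_r$, and put
\[
\mu_r=\mu*\varphi_r,\qquad d_r=I\mu-I\mu_r,\qquad v_r(x)=\int_\Omega G(x,y)\mu_r(y)\,dy .
\]
The function $d_r$ is nonnegative, and it vanishes outside the $r$-neighborhood of $K$ by the mean value property. In $\Omega$ we have $\Delta d_r=\mu_r$ and $Lv_r=\mu_r$. Therefore
\[
L(w-d_r-v_r)\le\mu_r-Vd_r-\mu_r\le0,\qquad
w-d_r-v_r\le I\mu_r\le C_r(1+|x|)^{2-n}.
\]
Lemma \ref{lem:max} yields $w\le d_r+v_r$.

Fix $x\in\Omega$ and an open set $O\supset K$ with $\overline O\subset B_2\setminus\{x\}$. On $\p O$ the functions $G^j(x,\cdot)$ are uniformly bounded and $\zeta$ has a positive minimum. By the maximum principle in $O\setminus K_j$, we get $G^j(x,\cdot)\le C\zeta$ there for large $j$, with $C$ independent of $j$. Hence $G(x,\cdot)\le C\zeta$ in $O\setminus K$. For small $r$ it follows that
\[
w(x)\le v_r(x)\le C\int\zeta\,\mu_r\,dy=C\int\zeta*\varphi_r\,d\mu .
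\]
Since $\zeta$ is bounded and subharmonic, $\zeta*\varphi_r\to\zeta$ boundedly at every point of $K$. The right side therefore tends to $C\int\zeta\,d\mu=0$, and $w(x)=0$.
\end{proof}

\begin{lemma}\label{lem:regular}
$\capacity(N)=0$.
\end{lemma}

\begin{proof}
Fix $t>0$ and consider the open set $O_t=\{x\in B_2\setminus K:\zeta(x)>t\}$. We first show that there is a finite measure $\nu$ such that
\begin{equation}\label{eq:dom}
u\le I\nu\quad\text{in }O_t .
\end{equation}
Fix $x_0$ with $|x_0|=3$. On $\p B_2$ we have $G^j(x_0,\cdot)\ge G^1(x_0,\cdot)\ge c_0>0$. By the maximum principle,
\begin{equation}\label{eq:Glow}
G^j(x_0,\cdot)\ge c_0\zeta_j\quad\text{in }B_2\setminus K_j .
\end{equation}
Let $F\subset O_t$ be a compact set with smooth boundary. Take $j$ so large that $\zeta_j>t$ on $F$; in particular $F\cap K_j=\emptyset$. Let $v$ be the continuous function which equals $u$ on $F$, solves $Lv=0$ in $\R^n\setminus(K_j\cup F)$, and vanishes on $\p K_j$ and at infinity. Since $Lu\ge0$, we have $v\le u$, and hence $Lv\ge0$ in $\R^n\setminus K_j$. So $v=\int G^j(\cdot,y)\,d\nu_F(y)$ for a measure $\nu_F$ on $F$. It follows that $u\le I\nu_F$ on $F$. By \eqref{eq:Glow},
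\[
c_0t\|\nu_F\|\le v(x_0)\le u(x_0).
\]
Now let $F$ run through an exhaustion of $O_t$. A subsequence of the measures $\nu_F$ converges weakly to a measure $\nu$, and their potentials converge to $I\nu$ in $L^1_{\rm loc}$. Thus $u\le I\nu$ almost everywhere in $O_t$. Since $u$ is continuous and $I\nu$ is the pointwise limit of its averages over balls, \eqref{eq:dom} follows.

Let $\xi\in K$ satisfy $\zeta(\xi)>t$. The set $\{\zeta\le t\}$ is thin at $\xi$ because $\zeta$ is subharmonic, and $N$ is thin at $\xi$ because it is polar. By Deny's theorem (\cite{De}, see also \cite[Chapter 7]{AG}), a set which is thin at $\xi$ misses an initial segment $\{\xi+r\omega:0<r<r(\omega)\}$ for almost every unit vector $\omega$. As $K\subset N\cup\{\zeta\le t\}$, almost every ray from $\xi$ has an initial segment contained in $O_t$.

Such a segment, traversed towards $\xi$, is a divergent curve. If $\W_1^\nu(\xi)$ were finite, then by \eqref{eq:dom} and Lemma \ref{lem:length}(b) one of these curves would have finite $g_u$-length. This contradicts completeness. Hence
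\[
K\cap\{\zeta>t\}\subset\{\W_1^\nu=\infty\},
\]
and this set is $\capacity$-null by (P3). Taking $t=1/k$, $k=1,2,\dots$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-B}]
By Lemma \ref{lem:singular} and Proposition \ref{prop:MV}, $u\ge c(n)\,\mathcal U_E$ in $\Omega$ for every compact $E\subset K\setminus N$. Fix $x\in\Omega$. By inner regularity there are increasing compact sets $E_k\subset K\setminus N$ such that $\B(E_k\cap B(x,r))\to\B((K\setminus N)\cap B(x,r))$ for all rational $r>0$. By continuity along increasing sequences, the same then holds for all $r>0$. Monotone convergence gives
\[
u(x)\ge c(n)\int_0^\infty\frac{\B((K\setminus N)\cap B(x,r))}{r^{n-2}}\,\frac{dr}r .
\]
By Lemma \ref{lem:regular} the numerator is at least $\B^*(K\cap B(x,r))$.
\end{proof}

\section{Proof of $(iii)\Rightarrow(ii)\Rightarrow(i)$: the capacity condition implies uniqueness}\label{sec:4}

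\begin{proof}[Proof of {\rm(iii)$\Rightarrow$(ii)}]
We use a convexity argument of Marcus and V\'eron \cite{MV1}. Let $\mathcal S$ be the class of complete conformal factors with $\Delta u\le u^p$. By hypothesis $U\in\mathcal S$. Put
\[
\kappa=\inf\{u(x)/U(x):\ u\in\mathcal S,\ x\in\Omega\}.
\]
By Theorem \ref{th-B}, (iii) and Proposition \ref{prop:MV}, every $u\in\mathcal S$ satisfies $u\ge c\,\mathcal U_K\ge c'U$, with constants depending only on $n$. Hence $0<\kappa\le1$.

Let $\eps=\kappa/2$. For $u\in\mathcal S$ put $w=(1+\eps)u-\eps U$. Then $w\ge u/2$, so $w$ is a complete conformal factor. Since $u$ is a convex combination of $w$ and $U$, we have $(1+\eps)u^p\le w^p+\eps U^p$. Therefore
\[
\Delta w\le(1+\eps)u^p-\eps U^p\le w^p,
\]
that is, $w\in\mathcal S$. It follows that $\kappa\le(1+\eps)u/U-\eps$ in $\Omega$. Taking the infimum over $u$ and $x$ gives $\kappa\le(1+\eps)\kappa-\eps$, so $\kappa=1$.

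Thus every complete conformal metric with $R\ge-1$ dominates $g_U$. On the other hand, $g_U$ dominates every conformal metric with $R\le-1$. This proves (ii).
\end{proof}

The implication (ii)$\Rightarrow$(i) is immediate.

\begin{proof}[Proof of {\rm(iii)$\Leftrightarrow$(iv)}]
By (P4), $K$ is thick at $\B$-quasi all of its points. So (iii) implies (iv).

Conversely, assume (iv). Let $\capacity(N)=0$ and let $B$ be an open ball. Since $\B((K\setminus N)\cap B(\xi,r))\ge\B^*(K\cap B(\xi,r))$, the set $(K\setminus N)\cap B$ is thick at $\B$-quasi every point of $K\cap B$. By (P4) it has the same $\B$ capacity as $K\cap B$. This is (iii).
\end{proof}

\section{Proof of $(i)\Rightarrow(iii)$: a loss of capacity implies nonuniqueness}\label{sec:5}

We need solutions of arbitrarily small mass which give a definite length to curves ending on a $\capacity$-null set. A measure with infinite Wolff potential $\W_1$, as used in \cite{Ka}, need not belong to $W^{-2,p}$, and then it may not be admissible in \eqref{eq:umu}. The next lemma provides a substitute.

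\begin{lemma}\label{lem:mixed}
Let $F\subset B_1$ be compact with $\capacity(F)=0<\B(F)$. There are nonzero measures $\nu_j$ on $F$, a set $Z$ with $\B(Z)=0$, and constants $A,c_1>0$ depending only on $n$, such that
\begin{equation}\label{eq:mixed1}
\|\nu_j\|\le2^{-j},\qquad \W_2^{\nu_j}\le A\quad\nu_j\text{-almost everywhere},
\end{equation}
and
\begin{equation}\label{eq:mixed2}
\liminf_{j\to\infty}\int_0^\rho\theta_{\nu_j}(\xi,r)^{\frac1m}\frac{dr}r\ge c_1
\qquad\text{for all }\xi\in F\setminus Z,\ \rho>0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a continuous function $\varphi$ with $\mathbf 1_{B_1}\le\varphi\le\mathbf 1_{B_2}$. On $\R^n\times(0,1)$ let
\[
T\nu(y,r)=r^{-m}\int\varphi\Big(\frac{x-y}r\Big)d\nu(x),\qquad d\lambda=r^{m-n-1}\,dy\,dr .
\]
For $i=1,2$ and $0\le\delta<1$ put
\[
Q_{i,\delta}^\nu(x)=\int_\delta^1\int_{\R^n}T\nu(y,r)^{\frac im}\,\varphi\Big(\frac{x-y}r\Big)\frac{dy}{r^n}\,\frac{dr}r .
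\]
By Fubini's theorem, $\int_{\{r>\delta\}}(T\nu)^{i/m}\,T\sigma\,d\lambda=\int Q_{i,\delta}^\nu\,d\sigma$ for every measure $\sigma$. If $|x-y|<r/2$, then $r^mT\nu(y,r)\ge\nu(B(x,r/2))$. If $|x-y|<2r$, then $r^mT\nu(y,r)\le\nu(B(x,4r))$. Hence
\begin{equation}\label{eq:Q}
c\int_0^{1/2}\theta_\nu(x,r)^{\frac im}\frac{dr}r\le Q_{i,0}^\nu(x)\le C\int_0^4\theta_\nu(x,r)^{\frac im}\frac{dr}r .
\end{equation}

For $0<\delta<1$ we minimize the convex functional
\[
\mathcal E_\delta(\nu)=\frac m{m+2}\int(T\nu)^{1+\frac2m}d\lambda+\frac m{m+1}\int_{\{r>\delta\}}(T\nu)^{1+\frac1m}d\lambda-\|\nu\|
\]
over the measures on $F$. It is weakly lower semicontinuous by Fatou's lemma. The first integral is at least $c\|\nu\|^p$ by Jensen's inequality, and $\mathcal E_\delta(0)=0$. So there is a minimizer $\nu^\delta$. Its mass and both of its integrals are bounded independently of $\delta$.

We claim that $\|\nu^\delta\|\to0$ as $\delta\to0$. Let $\nu$ be a weak limit along a sequence $\delta\to0$. By Fatou's lemma, $\int(T\nu)^{1+1/m}d\lambda<\infty$. By \eqref{eq:Q} this gives $\int\W_1^\nu d\nu<\infty$. Since $\capacity(F)=0$, (P2) shows that $\nu=0$, which proves the claim. Choose $\delta_j$ so that $\nu_j=\nu^{\delta_j}$ has mass at most $2^{-j}$.

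Put $P_j=Q^{\nu_j}_{2,0}+Q^{\nu_j}_{1,\delta_j}$. For a Borel set $E$, differentiating $\mathcal E_{\delta_j}(\nu_j-t\nu_j|_E)$ at $t=0^+$ gives $\int_EP_j\,d\nu_j\le\nu_j(E)$. So $P_j\le1$ holds $\nu_j$-almost everywhere, and \eqref{eq:mixed1} follows from \eqref{eq:Q}.

If $\sigma$ is a measure on $F$ with $\int\W_2^\sigma d\sigma<\infty$, then $\mathcal E_{\delta_j}(\nu_j+t\sigma)$ is finite for $t\ge0$. Differentiating at $t=0^+$ gives $\int P_j\,d\sigma\ge\|\sigma\|$. By (P2), the Borel set $Z_j=F\cap\{P_j<1\}$ has $\B(Z_j)=0$. As $\B(F)>0$, this also shows that $\nu_j\ne0$.

Let $Z=\bigcup Z_j$ and $\xi\in F\setminus Z$, and put $X_j=\int_0^8\theta_{\nu_j}(\xi,r)^{1/m}\frac{dr}r$. Integrating over $(r,2r)$ we see that $\theta_{\nu_j}(\xi,r)^{1/m}\le CX_j$ for $r\le4$. By \eqref{eq:Q},
\[
1\le P_j(\xi)\le C(X_j+X_j^2),
\]
so $X_j\ge c_1(n)$. The part of $X_j$ coming from $r\ge\rho$ is at most $\|\nu_j\|^{1/m}/\rho$, which tends to zero. This proves \eqref{eq:mixed2}.
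\end{proof}

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(iii)} and of the last assertion of Theorem \ref{th-A}]
Suppose that (iii) fails. We construct infinitely many solutions of \eqref{PDE}.

\smallskip
\emph{Step 1. The sets.} There are an open ball $B$ and a set $N$ with $\capacity(N)=0$ such that $\B((K\cap B)\setminus N)<\B(K\cap B)$. By (P1) we can choose open balls $B'\Subset B''\Subset B$ and an open set $D_0\supset(K\cap B)\setminus N$ with
\[
\B(D_0)<\B(K\cap\overline{B'}).
\]
The compact set $F=(K\cap\overline{B''})\setminus D_0$ is contained in $N$. Hence $\capacity(F)=0$, and $F$ has zero Lebesgue measure. Moreover $\B(F)>0$, since $K\cap\overline{B'}\subset F\cup D_0$.

Let $\nu_j$ and $Z$ be given by Lemma \ref{lem:mixed}. By Lemma \ref{lem:linear}, $\|I\nu_j\|_{L^p}^p\le C2^{-j}$, so $\nu=\sum\nu_j$ belongs to $\M(F)$. Choose an open set $D\supset D_0\cup Z$ which still satisfies $\B(D)<\B(K\cap\overline{B'})$, and put $D'=D\cup(\R^n\setminus\overline{B''})$. Then $D'$ is open and
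\begin{equation}\label{eq:KD}
K\setminus D'\subset F\setminus Z .
\end{equation}

Take $f\ge0$ and $\tau\in(0,1)$ such that $\phi=G_2*f\ge1$ on $D$ and $\tau^{-q}\|f\|_{L^q}^q<\B(K\cap\overline{B'})$. The set $\{\phi>\tau\}$ is open, and its $\B$ capacity is at most $\tau^{-q}\|f\|_{L^q}^q$. So the compact set $E_0=K\cap\overline{B'}\cap\{\phi\le\tau\}$ has $\B(E_0)>0$. By (P2) there is a nonzero $\sigma\in\M(E_0)$.

For $k=0,1,2,\dots$ define, in $\Omega$,
\[
v_k=\sup\{u_{\mu+\nu+k\sigma}:\ \mu\in\M(K\cap D')\}.
\]
The family on the right is directed upwards and consists of solutions bounded by $U$. By interior estimates, $v_k$ is the locally uniform limit of an increasing sequence from this family, and $\Delta v_k=v_k^p$ in $\Omega$.

\smallskip
\emph{Step 2. Each $v_k$ is complete.} Since $v_k\ge v_0$, it suffices to consider $v_0$. By Lemma \ref{lem:linear} and \eqref{eq:mixed1},
\begin{equation}\label{eq:v0}
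v_0\ge u_{\nu_j}\ge c(n)\,I\nu_j\quad\text{in }\Omega,\ \text{for all }j .
\end{equation}
In particular, $v_0$ has a positive lower bound near $K$. Suppose that a divergent curve $\gamma$ has $\int_\gamma v_0^{1/m}ds<\infty$. Then it converges to a point $\xi\in K$.

Assume first that $\xi\in D'$. Choose $\rho>0$ with $E=K\cap\overline{B(\xi,2\rho)}\subset D'$. By Proposition \ref{prop:MV}, $v_0\ge c\,\mathcal U_E$. In $B(\xi,\rho)\cap\Omega$ we then have
\[
U\le C\,\mathcal U_K\le C\,\mathcal U_E+C\rho^{2-n}\le C'v_0 .
\]
So the end of $\gamma$ has finite $g_U$-length. This is impossible, because $U$ is complete.

Otherwise $\xi\in F\setminus Z$ by \eqref{eq:KD}. Let $\gamma'$ be any tail of $\gamma$, and let $\rho>0$ be the distance from its initial point to $\xi$. By \eqref{eq:v0} and Lemma \ref{lem:length}(a),
\[
\int_{\gamma'}v_0^{\frac1m}ds\ge c(n)\int_0^\rho\theta_{\nu_j}(\xi,r)^{\frac1m}\frac{dr}r\qquad\text{for all }j .
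\]
By \eqref{eq:mixed2} the left side is at least $c(n)c_1$. This is again impossible, since the tails of a convergent integral tend to zero.

\smallskip
\emph{Step 3. Infinitely many $v_k$ are distinct.} Let $H:[0,\infty]\to[0,1]$ be smooth, equal to $1$ on $[0,\tau]$ and equal to $0$ on $[1,\infty]$. Let $\chi\in C_0^\infty(B'')$ satisfy $0\le\chi\le1$ and $\chi=1$ on $\overline{B'}$. By the smooth truncation theorem \cite[Section 3.3]{AH}, $\psi=\chi H(\phi)$ belongs to $W^{2,q}(\R^n)$. It is bounded, so $|\nabla\psi|^2\in L^q$ by the Gagliardo--Nirenberg inequality.

The function $\eta=\psi^{2q}$ belongs to $W^{2,q}$, is $\B$-quasicontinuous and has compact support. It vanishes on $D'$ and equals $1$ on $E_0$. Since $2q-2=2q/p$,
\[
|\Delta\eta|\le\eta^{1/p}h,\qquad h=C(|\Delta\psi|+|\nabla\psi|^2)\in L^q .
\]
By \eqref{eq:KD}, the set $K\cap\{\eta>0\}$ is contained in $F$, so it has zero Lebesgue measure.

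Let $\omega\in\M(K)$. Since $\omega\in W^{-2,p}$ and $u_\omega\in L^p$, mollification shows that $\eta$ is an admissible test function in \eqref{eq:umu}:
\[
\int u_\omega^p\,\eta\,dx-\int\eta\,d\omega=\int u_\omega\Delta\eta\,dx .
\]
Put $J=\int u_\omega^p\eta\,dx=\int_\Omega u_\omega^p\eta\,dx$. By H\"older's inequality, the right side is at most $J^{1/p}\|h\|_{L^q}$ in absolute value. Young's inequality then gives
\[
\frac12\int\eta\,d\omega-C\le J\le2\int\eta\,d\omega+C,
\]
with $C$ independent of $\omega$. For $\omega=\mu+\nu+k\sigma$ with $\mu\in\M(K\cap D')$ we have $\int\eta\,d\omega=\int\eta\,d\nu+k\|\sigma\|$. By monotone convergence,
\begin{equation}\label{eq:J}
\frac k2\|\sigma\|-C\le\int_\Omega v_k^p\,\eta\,dx\le2\|\nu\|+2k\|\sigma\|+C .
\end{equation}
These integrals are finite and tend to infinity with $k$. Hence infinitely many of the complete solutions $v_k$ are distinct. This finishes the proof of Theorem \ref{th-A}.
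\end{proof}

\section{Proof of Theorem \ref{th-C} and of the corollaries}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{th-C}]
Let $\ell_k=\frac1n(k+1)2^{-nk/m}$ for $k\ge0$. Since $n/m>2$,
\[
2^{-n/m}\le\frac{\ell_{k+1}}{\ell_k}\le2^{1-n/m}<\frac12 .
\]
Start from the cube of side $\ell_0$ centered at the origin, and replace each cube of side $\ell_k$ by its $2^n$ corner cubes of side $\ell_{k+1}$. The limit is a Cantor set $K\subset B_1$ of zero Lebesgue measure, with connected complement. Let $\sigma$ be the probability measure on $K$ which gives mass $2^{-nk}$ to each cube of generation $k$.

For $\xi\in K$ and $\ell_{k+1}<r\le\ell_k$ we have $\sigma(B(\xi,r))\asymp2^{-nk}$. Hence
\[
\theta_\sigma(\xi,r)^{\frac1m}\asymp\frac1{\log(2/r)},\qquad\xi\in K,\ 0<r\le1 .
\]
So $\W_1^\sigma=\infty$ on $K$, while $\W_2^\sigma$ is bounded on $K$. By (P2) and (P3), $\capacity(K)=0<\B(K)$.

By Lemma \ref{lem:length}(a), the harmonic function $I\sigma$ is a complete conformal factor. It defines a scalar flat metric.

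By Lemma \ref{lem:linear}, $c(s)I\sigma\le u_{s\sigma}\le sI\sigma$ for every $s>0$. So each $u_{s\sigma}$ solves \eqref{PDE}. These solutions are distinct: $K$ has zero measure, so by \eqref{eq:umu} the restriction of $u_{s\sigma}$ to $\Omega$ determines $s\sigma$.

For the positive case we use the iteration of Kalton and Verbitsky \cite{KV}. Let $C_0$ be the constant in the first inequality of \eqref{eq:KV} for $\sigma$, and take $s>0$ with $C_0(2s)^p\le s$. The sequence
\[
w_0=sI\sigma,\qquad w_{k+1}=I(w_k^p)+sI\sigma
\]
is increasing and bounded by $2sI\sigma$. Its limit $w$ is locally bounded in $\Omega$ and solves $-\Delta w=w^p$ there, so it is smooth. Since $sI\sigma\le w\le2sI\sigma$, the Kelvin transform of $w$ is bounded above and away from zero near the origin. It therefore extends as a smooth positive solution. Thus $w$ is a complete conformal factor, and $R(g_w)=1$ by \eqref{eq:gu}.

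All three kinds of conformal factors are comparable to $I\sigma$, so the metrics are bi-Lipschitz equivalent.
\end{proof}

\begin{remark}
Uniqueness can fail even when $K$ is the closure of its interior. Add to the Cantor set above a sequence of disjoint closed balls in its complement which accumulate exactly on the Cantor set. Take the radii so small that the union of the balls has smaller $\B$ capacity than the Cantor set. The new compact set still satisfies \eqref{eq:Lab}, and it violates (iii).
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
At interior points of $K$ the hypothesis holds with $d=n$. By (P5),
\[
\B(K\cap B(\xi,r))\ge\B^*(K\cap B(\xi,r))\ge c\,\H^d_\infty(K\cap B(\xi,r))^{m/d}.
\]
So for every $\xi\in K$ the ratio $r^{-m}\B^*(K\cap B(\xi,r))$ is bounded away from zero along a sequence $r\to0$. Since $\B^*$ is monotone, the integrals in \eqref{eq:Lab} and in (iv) both diverge. Existence follows from Labutin's theorem, and uniqueness from Theorem \ref{th-A}.

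If $n=3$ and the component of $K$ containing $\xi$ is not a point, then $\H^1_\infty(K\cap B(\xi,r))\ge cr$ for small $r$. The hypothesis then holds with $d=1>\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Let $v_0$ be the complete solution from Section \ref{sec:5}, and put $g_0=g_{v_0}$ and $h=g_U$, so that $g_0\le h$. Since $U\ge v_k$ for all $k$, \eqref{eq:J} gives $\int_\Omega v_0^p\eta\,dx<\infty=\int_\Omega U^p\eta\,dx$. Hence $U/v_0$ is unbounded.

For every $a>0$, both $(a+t)g_0$ and $(a+t)h$ are Yamabe flows. In particular, $(1+t)g_0$ is a complete flow starting from $g_0$.

To obtain a second one, exhaust $\Omega\subset\S^n$ by smooth relatively compact domains $\Omega_j$. On $\Omega_j$ solve the Yamabe flow, which is a scalar parabolic equation for the conformal factor, with initial value $g_0$ and boundary value $g_0+th$. Compare the solution $g_j(t)$ with the flows $(1+t)g_0$, $(1+t)h$ and $(a_j+t)h$, where $a_j>0$ satisfies $a_jh\le g_0$ on $\overline{\Omega_j}$. This gives
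\[
\max\{(1+t)g_0,\ th\}\le g_j(t)\le(1+t)h .
\]
These bounds make the equation uniformly parabolic on compact sets, so $g_j(t)$ exists for all $t\ge0$. By the Krylov--Safonov and Schauder estimates, a subsequence converges smoothly on compact subsets of $\Omega\times[0,\infty)$.

The limit $g(t)$ is a Yamabe flow with $g(0)=g_0$. It is complete because $g(t)\ge g_0$. Finally, $g(t)\ge th$ and $U/v_0$ is unbounded, so $g(t)\ne(1+t)g_0$ for every $t>0$.
\end{proof}

\end{document}
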